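\documentclass[a4paper,11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\Rm}{\mathrm{Rm}}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\Sc}{\mathrm R}
\newcommand{\ISD}{\mathrm{ISD}}
\newcommand{\Lie}{\mathcal L}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cG}{\mathcal G}
\newcommand{\cO}{\mathcal O}
\newcommand{\cW}{\mathcal W}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\dd}{\mathrm d}
\newcommand{\eps}{\epsilon}
\DeclareMathOperator{\tr}{tr}

\title{On the rigidity of Ricci shrinkers\\ with subquadratic curvature growth}
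\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that a complete Ricci shrinker whose curvature is $o(d^2)$ at
infinity is isolated in the pointed Gromov--Hausdorff topology, unless it
has a nontrivial formal power series deformation. In particular, it is
isolated if it has no infinitesimal solitonic deformations, which Li, Yan
and Zhang proved for asymptotically conical shrinkers. No model for the
ends is assumed. In the asymptotically conical case we show that the formal
criterion is also necessary. As an application, the product of the
four-dimensional FIK shrinker with any Euclidean space is isolated.
\end{abstract}

\tableofcontents

\section{Introduction}

A Ricci shrinker is a complete connected Riemannian manifold $(M^n,g)$ with
a function $f$ such that
\[
 \Ric+\nabla^2f=\tfrac12g,\qquad \Sc+|\nabla f|^2=f .
\]
The second equation only fixes the additive constant in $f$. Shrinkers occur
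as blow-up limits of the Ricci flow, and such limits are taken on compact
sets. It is therefore natural to ask when a shrinker can be recognized from
an approximate copy of a large compact piece. We call $(M,g,f)$ \emph{rigid}
if, for each minimum point $p$ of $f$, there is a pointed Gromov--Hausdorff
neighborhood of $(M,g,p)$ in which every $n$-dimensional shrinker, based at
a minimum point of its potential, is isometric to $(M,g)$.

For compact $M$ this is a finite-dimensional problem. Following Koiso's work
on Einstein metrics \cite{Koiso}, Podest\`a--Spiro \cite{PS} described the
nearby shrinkers by analytic equations on the space of infinitesimal
solitonic deformations
\[
 \ISD=\{h\in H^2_f(S^2T^*M):\ Lh=0,\ \delta_fh=0\},\qquad L=\Delta_f+2\Rm .
\]
Kr\"oncke \cite{Kr} studied the higher-order obstructions, and Li--Zhang
\cite{LZ} showed that a compact shrinker is rigid exactly when it is
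obstructed at some finite order.

In the noncompact case, rigidity has been proved for particular geometries
at infinity. The Gaussian shrinker is rigid by Yokota \cite{Yo} and Li--Wang
\cite{LW1}, and round cylinders are rigid by Li--Wang \cite{LWcyl} and
Colding--Minicozzi \cite{CM}. Li--Zhang \cite{LZ} treated further cylinders,
and Fang--Li \cite{FL} recently proved that $N\times\R^d$ is rigid for every
compact Einstein manifold $N$ that is rigid as a shrinker. Li--Yan--Zhang
\cite[Theorem~1.2]{LYZ} proved that an asymptotically conical (AC) shrinker
with $\ISD=\{0\}$ is rigid. Their proof rests on a global slice theorem built
on expansions along the cone, which also leads to a \L ojasiewicz inequality
\cite{LYZ2}. As Fang--Li point out, the obstacle to a general criterion is
that a nearby shrinker is uncontrolled outside a compact set. It need not
even be diffeomorphic to $M$ a priori.

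We give such a criterion. The AC condition amounts to $|\Rm|=O(d^{-2})$,
where $d$ is the distance from $p$. We replace it by
\begin{equation}\label{S}
 |\Rm|=o(d^{2})\quad\text{at infinity, or equivalently}\quad |\Rm|=o(f).
\end{equation}
This holds whenever the curvature is bounded, and no complete shrinker with
unbounded curvature seems to be known. In dimension four, \eqref{S} is
equivalent to $\Sc=o(f)$ by Lemma~\ref{lem:four}, while $\Sc\le f$ holds on
every shrinker.

\begin{Theorem}[Infinitesimal rigidity implies rigidity]\label{thm:ISD}
A Ricci shrinker which satisfies \eqref{S} and has $\ISD=\{0\}$ is rigid.
\end{Theorem}

The hypothesis $\ISD=\{0\}$ fails on many rigid shrinkers, including the
round cylinders, and we weaken it as well. Put
$\Phi(g,f)=\frac12g-\Ric_g-\nabla^2_gf$.

\begin{Definition}\label{def:formal}
A smooth tensor is \emph{tempered} if it and each of its covariant
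derivatives are $O(e^{\gamma f})$ for every $\gamma>0$. A \emph{nontrivial
formal deformation} of $(M,g,f)$ is a formal power series
\[
 (g_t,f_t)=(g,f)+\sum_{j\ge m}t^j(h_j,u_j),\qquad m\ge1,
\]
with tempered coefficients, such that $\Phi(g_t,f_t)=0$,
$0\ne h_m\in\ISD$ and $u_m=\frac12\tr h_m$. The $u_j$ are taken modulo
constants. If there is no such series, the shrinker is \emph{formally rigid}.
\end{Definition}

\begin{Theorem}[Formal rigidity implies rigidity]\label{thm:formal}
A formally rigid Ricci shrinker which satisfies \eqref{S} is rigid.
\end{Theorem}

In the class considered in \cite{LYZ}, this criterion is exact.

\begin{Theorem}[The converse]\label{thm:converse}
An AC or compact Ricci shrinker is rigid if and only if it is formally
rigid. If it is not, there is a real-analytic arc of shrinker metrics $g_t$
on $M$, with $g_0=g$, such that $g_t$ is not isometric to $g$ for small
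$t\ne0$.
\end{Theorem}

The compact case is essentially contained in \cite{PS,LZ}, and is included
for use in the following application. For a shrinker $(N,g_N,f_N)$, let
$\mathscr E_\lambda$ be the space of symmetric two-tensors
$\eta\in H^2_{f_N}$ with $L\eta=\lambda\eta$ and $\delta_{f_N}\eta=0$.

\begin{Theorem}[Products]\label{thm:product}
Let $(N^q,g_N,f_N)$ be a formally rigid shrinker which satisfies \eqref{S}
and has no nonzero parallel vector field. Suppose that
\begin{equation}\label{eq:positive}
 \int_N\Bigl(f_N+j-\frac q2\Bigr)|\eta|^2e^{-f_N}\,\dd V>0
 \qquad\text{for all integers }j\ge1\text{ and }0\ne\eta\in\mathscr E_{j/2}.
\end{equation}
Then $N\times\R^d$ is rigid for every $d$.
\end{Theorem}

An Einstein factor has $f_N=q/2$, so Theorems~\ref{thm:converse}
and~\ref{thm:product} recover \cite[Theorem~1.1]{FL}. The factor may now
also be noncompact or non-Einstein. The linear stability theorem of
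Naff--Ozuch \cite{NO} gives the following example, whose case $d=0$ is
\cite[Corollary~1.3]{LYZ}.

\begin{Corollary}\label{cor:FIK}
The product of the four-dimensional Feldman--Ilmanen--Knopf shrinker
\cite{FIK} with $\R^d$ is rigid for every $d\ge0$.
\end{Corollary}

We outline the proof of Theorem~\ref{thm:formal}. Suppose another shrinker
is at distance $a$ from $M$ on a fixed compact core. We extend the
identification of the cores along the two gradient flows, so that the soliton
vector fields agree outside the core. There the difference of the curvatures
solves an elliptic equation, and the difference $h$ of the metrics solves a
transport equation. By \eqref{S}, the metric enters the first equation with
small coefficients on the scale $f^{-1/2}$. A maximum principle then bounds
$h$ by roughly $ae^{\gamma f}$ for any $\gamma>0$, as long as this quantity
is small. The two shrinkers thus stay close until the Gaussian weight has
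dropped below every power of $a$. Cutting off there gives a solution of the
soliton equation to infinite order in $a$, and the real Nullstellensatz
turns a sequence of such solutions into a formal arc. The gauge only has to
be fixed to finite order, so no slice theorem is needed.

Several ingredients come from earlier work. The coupled system for the
difference of two solutions is a stationary version of Kotschwar's
\cite{Ko}. Pseudolocality was applied along the gradient flow in
\cite{LW1,CM,LZ} and \cite[Lemma~6.9]{LYZ}. Playing such an extension
against a Gaussian gain goes back to \cite{CIM,CM}. Expansions to arbitrary
order near cylinders were obtained by Bamler--Lai \cite{BL} for mean
curvature flow. Our linear theory adapts \cite{CM,LZ} and the barrier
argument of \cite[\S4.1]{LYZ}. For Einstein factors, the quadratic
obstruction in Section~\ref{sec:product} is the one found in \cite{FL}.

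Some questions remain open. We do not remove \eqref{S}: at quadratic growth,
$2\Rm$ is no longer a small perturbation of $\Delta_f$, and both our linear
and our nonlinear estimates break down. We do not prove the converse for
general ends. Finally, the shrinker of Bamler--Cifarelli--Conlon--Deruelle
\cite{BCCD} satisfies \eqref{S} and is neither AC nor a product. Its rigidity
would now follow from $\ISD=\{0\}$, which we have not verified.

Section~\ref{sec:prelim} collects background material, and
Section~\ref{sec:linear} contains the linear theory.
Section~\ref{sec:comparison} proves the comparison estimate.
Theorems~\ref{thm:ISD}, \ref{thm:formal} and~\ref{thm:converse} are proved in
Section~\ref{sec:formal}, and products are treated in
Section~\ref{sec:product}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Conventions}

Let $X=\nabla f$, with flow $\Psi_s$. We identify vector fields with
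one-forms, and write $\Delta_f=\Delta-\nabla_X$ and
$\delta_fh=\delta h-h(X,\cdot)$, where $\delta$ is the divergence. The spaces
$L^2_f$, $H^k_f$ and the product $\langle\cdot,\cdot\rangle_f$ use the measure
$e^{-f}\dd V$. The symbol $*$ denotes a metric contraction.

On every shrinker $\Sc\ge0$ \cite{Chen}, so $|X|^2\le f$ and $\sqrt f$ is
$\frac12$-Lipschitz. Volume growth is polynomial, and
\begin{equation}\label{eq:f}
 \Delta_ff=\tfrac n2-f,\qquad
 \tfrac14(d-5n)_+^2\le f\le\tfrac14(d+\sqrt{2n})^2;
\end{equation}
see \cite{CZ,HM}. The inclusion $H^1_f\subset L^2_f$ is compact, and
\begin{equation}\label{eq:Poincare}
 \int_Mf|u|^2e^{-f}\le\int_M\bigl(n|u|^2+4|\nabla u|^2\bigr)e^{-f}
\end{equation}
for all tensors $u\in H^1_f$ \cite[Lemmas~3.1 and~3.2]{LYZ}. We use the
standard identities $\delta_f\Ric=0$, $L\Ric=\Ric$, and
\begin{equation}\label{eq:commute}
\begin{gathered}
 \Delta_f\dd v=\dd(\Delta_f+\tfrac12)v,\qquad
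 \delta_f\Delta_fZ=(\Delta_f+\tfrac12)\delta_fZ,\qquad
 \delta_f\Lie_Zg=(\Delta_f+\tfrac12)Z+\dd\delta_fZ,\\
 \delta_fLh=(\Delta_f+\tfrac12)\delta_fh,\qquad
 L\Lie_Zg=\Lie_{(\Delta_f+1/2)Z}\,g ;
\end{gathered}
\end{equation}
see \cite{CM,LZ}. The linearization of $\Phi$ at $(g,f)$ is
\begin{equation}\label{eq:D}
 \cD(h,u)=\tfrac12Lh-\tfrac12\Lie_{\delta_fh}\,g
 +\nabla^2\bigl(\tfrac12\tr h-u\bigr).
\end{equation}
It annihilates the pairs $\Lie_Z(g,f)=(\Lie_Zg,Zf)$.

\subsection{The associated Ricci flow}

The Ricci flow of a shrinker is $g(-e^{-s})=e^{-s}\Psi_s^*g$. We quote four
results, none of which needs a global curvature bound.

\begin{itemize}
\item[(a)] \emph{Derivative estimates} \cite{Shi}. If a Ricci flow has
$|\Rm|\le\eps r^{-2}$, with $\eps\le1$, on a relatively compact region
$B_t(x,r)\times[t-r^2,t]$, then
$|\nabla^j\Rm|(x,t)\le C(n,j)\eps r^{-2-j}$.

\item[(b)] \emph{Noncollapsing} \cite[Theorem~1.2]{LW2}. Each shrinker has a
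constant $\kappa>0$ such that $|B(x,r)|\ge\kappa r^n$ whenever
$\Sc\le r^{-2}$ on $B(x,r)$.

\item[(c)] \emph{Pseudolocality} \cite[Theorem~1.6]{LW2}. For
$0<\alpha\le\frac12$ there is $\eps_0(n,\alpha)\in(0,1)$ with the following
property. If $r\le1$, and a ball in a shrinker has $|B(x,r)|\ge\alpha r^n$
and $|\Rm|\le r^{-2}$, then the associated flow has
$|\Rm|\le(\eps_0r)^{-2}$ on $B(x,r/2)\times[-1,-1+(\eps_0r)^2]$.

\item[(d)] \emph{Smooth convergence}
\cite[Theorem~1.1 and Proposition~5.8]{LLW}; see also \cite[\S6.5]{LYZ}.
Suppose $n$-dimensional shrinkers $(M_i,g_i,f_i,p_i)$, based at minimum
points, converge to the shrinker $(M^n,g,p)$ in the pointed
Gromov--Hausdorff sense. Then a subsequence converges in the smooth
Cheeger--Gromov sense, together with the potentials.
\end{itemize}

In (d) the limiting potential is $f$. Indeed, its difference from $f$ has a
parallel gradient which vanishes at $p$, and both functions are normalized.

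\subsection{Subquadratic curvature growth}

\begin{Lemma}\label{lem:flat}
Suppose $M$ is noncompact and satisfies \eqref{S}. As $x\to\infty$, we have
$|X|^2/f\to1$ and $|\nabla^j\Rm|=o(f^{1+j/2})$ for all $j$, and
$(M,f(x)g,x)$ converges smoothly to $\R^n$.
\end{Lemma}

\begin{proof}
The first claim follows from $|X|^2=f-\Sc$. Put $r=f(x)^{-1/2}$. In time
$O(r^2)$ the flow $\Psi_s$ moves points near $x$ by $O(r)$. Hence the
associated Ricci flow has curvature $o(r^{-2})$ on
$B(x,r)\times[-1-r^2,-1]$, and (a) gives the second claim. By (b), the
rescaled manifolds subconverge smoothly to a complete flat manifold with
Euclidean volume growth, which must be $\R^n$.
\end{proof}

Munteanu--Wang \cite{MW} proved that a four-dimensional shrinker with bounded
scalar curvature has bounded curvature. The next lemma is a variant of this,
obtained by a standard blow-up. It is not used later.

\begin{Lemma}\label{lem:four}
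If $n=4$ and $\Sc=o(f)$, then \eqref{S} holds.
\end{Lemma}

\begin{proof}
Suppose $y_j\to\infty$ and $|\Rm|(y_j)\ge cf(y_j)$ with $c>0$. Let $x_j$
maximize $|\Rm|(1-d(y_j,\cdot))^2$ on $B(y_j,1)$, and put $Q_j=|\Rm|(x_j)$.
The numbers $\theta_j=f(x_j)/Q_j$ are bounded. We work in the metrics
$g_j=Q_jg$. On balls about $x_j$ whose radii tend to infinity,
\[
 |\Rm|\le4,\qquad |\nabla f|^2=(1+o(1))\theta_j,\qquad \Sc=o(\theta_j).
\]
By (a) and (b), a subsequence converges smoothly to a nonflat limit. Testing
$\Delta_f\Sc=\Sc/Q_j-2|\Ric|^2$ against a cutoff shows that
$\int|\Ric|^2=o(\theta_j)$ on balls of fixed radius. So the limit is
Ricci-flat. Moreover, $v_j=\theta_j^{-1/2}(f-f(x_j))$ satisfies
$|\nabla v_j|\to1$ and
$\nabla^2v_j=\theta_j^{-1/2}\bigl(g_j/(2Q_j)-\Ric\bigr)\to0$ in
$L^2_{\rm loc}$. Thus the limit has a parallel unit vector field. A
Ricci-flat four-manifold with such a field is flat, a contradiction.
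\end{proof}

From now on $(M,g,f)$ is a fixed shrinker satisfying \eqref{S}.

\section{Weighted analysis of tempered tensors}\label{sec:linear}

Let $\cA$ denote the tempered tensors of any given type, with the seminorms
\[
 \|u\|_{k,\gamma}=\sup_Me^{-\gamma f}\sum_{j\le k}|\nabla^ju|,
 \qquad k\ge0,\ \gamma>0 .
\]
Products and covariant derivatives are continuous on $\cA$. By
Lemma~\ref{lem:flat}, $f$ and $\Rm$ have polynomial growth together with all
their derivatives, so they are tempered. Tempered tensors lie in every
$H^k_f$ and can be integrated by parts.

\subsection{Green operators}

\begin{Lemma}\label{lem:Green}
Let $V$ be a real constant acting on a tensor bundle, or let $V=2\Rm$ on
$S^2T^*M$. Then $\Delta_f+V$, with form domain $H^1_f$, is self-adjoint and
bounded above, and has compact resolvent. Its eigentensors are tempered. Its
Green operator, which vanishes on the kernel and is the inverse on the
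orthogonal complement, maps $\cA$ continuously to $\cA$.
\end{Lemma}

\begin{proof}
Since $|V|=o(f)$, inequality \eqref{eq:Poincare} shows that $V$ is form
bounded relative to $\Delta_f$ with bound zero. This gives the first
assertion. The rest of the proof applies equally to $V$ plus a constant.

Let $u\in H^1_f$ solve $(\Delta_f+V)u=v\in\cA$, and let
$0<\gamma\le\frac14$. By \eqref{eq:f},
$\Delta_fe^{\gamma f}\le\gamma\bigl(\frac n2-(1-\gamma)f\bigr)e^{\gamma f}$.
Choose $T$ so that on $\{f\ge T\}$,
\[
 (\Delta_f+|V|)e^{\gamma f}\le-e^{\gamma f},\qquad f>n+4|V| .
\]
Put $B=\|v\|_{0,\gamma}+\sup_{\{f\le T+1\}}|u|$ and
$w=(|u|-Be^{\gamma f})_+$. Then $w\in H^1_f$ vanishes on $\{f\le T+1\}$. By
Kato's inequality, $(\Delta_f+|V|)(|u|-Be^{\gamma f})\ge0$ weakly on
$\{f>T\}$. Testing with $w$ gives
$\int|\nabla w|^2e^{-f}\le\int|V|w^2e^{-f}$. By \eqref{eq:Poincare},
$\int(f-n-4|V|)w^2e^{-f}\le0$, so $w=0$.

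Interior estimates give $B\le C(\|u\|_{L^2_f}+\|v\|_{0,\gamma})$. By
Lemma~\ref{lem:flat}, they also apply uniformly on balls of radius
$f^{-1/2}$, at the cost of a power of $f$ for each derivative. Hence
\[
 \|u\|_{k,2\gamma}\le C_{k,\gamma}\bigl(\|u\|_{L^2_f}+\|v\|_{k,\gamma}\bigr).
\]
Since the Green operator is bounded on $L^2_f$, the lemma follows.
\end{proof}

We write $G_0$, $G_{1/2}$ and $G_L$ for the Green operators of $\Delta_f$,
$\Delta_f+\frac12$ and $L$. In particular, $\ISD$ is a finite-dimensional
subspace of $\cA$.

\subsection{The linearized soliton equation}

Let $\cW$ be the space of tempered pairs $w=(h,u)$, where $h$ is a symmetric
two-tensor and $u$ is a function modulo constants. Let $\Pi w$ be the
$L^2_f$-orthogonal projection of $h$ to $\ISD$. For $\xi\in\ISD$, put
$\iota\xi=(\xi,\frac12\tr\xi)$.

\begin{Proposition}\label{prop:split}
There are continuous linear maps $\cZ:\cW\to\cA(TM)$ and
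$\cG:\cA(S^2T^*M)\to\cW$ such that every $w\in\cW$ satisfies
\begin{equation}\label{eq:split}
 w=\iota\Pi w+\cG\cD w+\Theta w,\qquad \Theta w:=\Lie_{\cZ w}(g,f).
\end{equation}
Moreover, $\Theta^2=\Theta$.
\end{Proposition}

\begin{proof}
For a tempered one-form $\omega$, let
$\omega^\circ=\omega-\dd G_0\delta_f\omega$. The map
$\omega\mapsto\omega^\circ$ is the orthogonal projection to $\ker\delta_f$,
and it commutes with $\Delta_f$ by \eqref{eq:commute}. Given $h$, write
$\omega=\delta_fh=\dd\phi+\omega^\circ$ with $\phi=G_0\delta_f\omega$.

We claim that $\phi$ and $\omega^\circ$ are orthogonal to the respective
kernels of $\Delta_f+\frac12$. If a function $\ell$ is in the kernel, then
$\Delta_f\dd\ell=0$, so $\nabla^2\ell=0$. Therefore
\[
 \tfrac12\langle\phi,\ell\rangle_f=\langle\omega,\dd\ell\rangle_f
 =-\langle h,\nabla^2\ell\rangle_f=0 .
\]
If a one-form $Y$ is in the kernel, then $\delta_f\Lie_{Y^\circ}g=0$ by
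\eqref{eq:commute}. So $Y^\circ$ is Killing, and
$\langle\omega^\circ,Y\rangle_f=\langle\delta_fh,Y^\circ\rangle_f=0$.

By the claim and \eqref{eq:commute}, the field
$Z=\frac12\dd G_{1/2}\phi+(G_{1/2}\omega^\circ)^\circ$ solves
$\delta_f\Lie_Zg=\delta_fh$. Thus $Ph=h-\Lie_Zg$ is the orthogonal projection
to $\ker\delta_f$. It is continuous on $\cA$ and commutes with $L$. Being
symmetric, it also commutes with the projection to $\ker L$.

Subtracting $\Lie_Z(g,f)$ from $w$ changes neither $\Pi w$ nor
$\sigma=\cD w$, so we may assume $\delta_fh=0$. Then
$\sigma=\frac12Lh+\nabla^2v$, where $v=\frac12\tr h-u$. Consequently
\[
 P\sigma=\tfrac12Lh,\qquad
 \delta_f\delta_f\sigma=\Delta_f(\Delta_f+\tfrac12)v .
\]
Put $h_\sigma=2G_LP\sigma$, $v_\sigma=G_{1/2}G_0\delta_f\delta_f\sigma$ and
$\cG\sigma=(h_\sigma,\frac12\tr h_\sigma-v_\sigma)$. The tensor $h-h_\sigma$
is the projection of $h$ to $\ker L$. It lies in $\ker\delta_f$, so it equals
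$\Pi w$. Modulo constants, $v_\sigma-v$ is a function $\ell$ in the kernel of
$\Delta_f+\frac12$. Since $\nabla^2\ell=0$, we have $X\ell=\ell/2$, and
\[
 w-\iota\Pi w-\cG\sigma=(0,\ell)=\Lie_{2\nabla\ell}(g,f).
\]
All these operations are linear and continuous, which proves
\eqref{eq:split}. Finally, $\Pi\Theta=0$ and $\cD\Theta=0$. Applying
\eqref{eq:split} to $\Theta w$ gives $\Theta^2=\Theta$.
\end{proof}

\section{Comparison with nearby shrinkers}\label{sec:comparison}

\subsection{The propagation estimate}

The following is the main estimate of the paper. Nothing is assumed about the
curvature of the second shrinker.

\begin{Proposition}\label{prop:propagate}
Let $M$ be noncompact, $k\ge2$ and $0<\gamma\le\frac12$. For every
sufficiently large $T$ there are $b_0,c,C>0$ with the following property. Let
$(M',g',f')$ be an $n$-dimensional shrinker, and let $\phi:M\to M'$ be an
open embedding with $\phi^*(\nabla^{g'}f')=X$ on $\{f\ge T\}$. Put
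$h=\phi^*g'-g$. If $0<b\le b_0$ and
$\|h\|_{C^{k+3}(\{T\le f\le2T\})}\le b$, then
\[
 \sum_{j\le k}f^{-j/2}|\nabla^jh|\le Cbe^{\gamma f}
 \qquad\text{wherever }f\ge T\text{ and }be^{\gamma f}\le c .
\]
\end{Proposition}

\begin{proof}
Identify $M$ with its image, and use primes for the geometry of $g'$. We
choose, in this order, a small $\eps$, a large $A$, a small $c$, a large $T$
and a small $b_0$. In this proof $C$ and $C_1$ depend only on $n,k,\gamma$.
By Lemma~\ref{lem:flat}, we may assume that on $\{f\ge T\}$
\[
 \eps f\ge1,\qquad |X|^2\ge f/2,\qquad
 |\nabla^j\Rm|\le\tfrac\eps2f^{1+j/2}\quad(j\le k+1).
\]
Set $S_j=(\nabla')^j\Rm'-\nabla^j\Rm$ and
\[
 y=\sum_{j\le k}f^{-j/2}|\nabla^jh|,\qquad
 \sigma=\sum_{j\le k-1}f^{-1-j/2}\bigl(|S_j|+f^{-1/2}|\nabla S_j|\bigr).
\]
Call a point \emph{good} if
\begin{equation}\label{eq:good}
 y\le\tfrac1{10},\qquad
 |(\nabla')^j\Rm'|_{g'}\le\eps f^{1+j/2}\quad(j\le k+1).
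\end{equation}
Define $T_b$ by $be^{\gamma T_b}=c$. If $b_0$ is small, then $T_b\ge2T$,
and the points of $\{T\le f\le2T\}$ are good and satisfy $y+\sigma\le Cb$.
Let $T^*\in[2T,T_b]$ be the largest number such that
$D=\{T\le f\le T^*\}$ consists of good points.

\smallskip
\emph{Step 1. The coupled system.} We claim that on $D$ we have
$\sigma\le C\eps$ and
\begin{align}
 |\Delta_fS_j|&\le C\eps f^{2+j/2}(y+\sigma) &&(j\le k-1),\label{eq:PDE}\\
 |\nabla_X\nabla^jh|&\le Cf^{1+j/2}(\sigma+\eps y) &&(j\le k).\label{eq:ODE}
\end{align}
The tensor $\Gamma=\nabla'-\nabla=(g')^{-1}*\nabla h$ satisfies
$|\nabla^a\Gamma|\le Cf^{(a+1)/2}y$ for $a\le k-1$. Also
\begin{equation}\label{eq:dS}
 \nabla S_j=S_{j+1}+\Gamma*(\nabla')^j\Rm' ,
\end{equation}
which gives $\sigma\le C\eps$. On any shrinker, the evolution equation of the
curvature becomes
\[
 \Delta_f\nabla^j\Rm=\bigl(1+\tfrac j2\bigr)\nabla^j\Rm
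 +\sum_{a\le j}\nabla^a\Rm*\nabla^{j-a}\Rm .
\]
The right-hand sides for $g'$ and $g$ differ by at most
$C\eps f^{2+j/2}(y+\sigma)$. Both drift Laplacians have the same drift $X$.
So for $U=(\nabla')^j\Rm'$,
\[
 (\Delta'_{f'}-\Delta_f)U=\bigl((g')^{-1}-g^{-1}\bigr)*(\nabla')^2U
 +\Gamma*\nabla'U+(\nabla\Gamma+\Gamma*\Gamma+X*\Gamma)*U .
\]
By \eqref{eq:good} and $|X|\le f^{1/2}$, this is at most $C\eps f^{2+j/2}y$.
This proves \eqref{eq:PDE}.

Next, $\Lie_Xg'=g'-2\Ric'$ and $\Lie_Xg=g-2\Ric$. Since
$\nabla X=\frac12\mathrm{Id}-\Ric$, subtraction gives
\[
 \nabla_Xh=\Ric\circ h+h\circ\Ric-2(\Ric'-\Ric),\qquad
 \Ric'-\Ric=\tr_gS_0+\bigl((g')^{-1}-g^{-1}\bigr)*\Rm' .
\]
Differentiating $j$ times and using \eqref{eq:dS} bounds $\nabla^j\nabla_Xh$
by the right-hand side of \eqref{eq:ODE}. The commutator
$[\nabla_X,\nabla^j]h$ is a sum of terms $\nabla^{a+1}X*\nabla^{j-a}h$ and
$\nabla^a(\Rm*X)*\nabla^{j-1-a}h$ with $a<j$. Each is at most
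$C\eps f^{1+j/2}y$. This proves \eqref{eq:ODE}.

\smallskip
\emph{Step 2. The maximum principle.} Put
\[
 Y=\max_De^{-\gamma f}y,\qquad \Sigma=\max_De^{-\gamma f}\sigma,\qquad
 B=b+\eps e^{-\gamma T^*}.
\]
At points of $D$ with $f\le T+2$ or $f\ge T^*-2$, we have
$\sigma\le CBe^{\gamma f}$. By \eqref{eq:f}, the function
$U_j=f^{1+j/2}e^{\gamma f}$ satisfies
\[
 \Delta_fU_j\le\bigl(C-\gamma(1-\gamma)f\bigr)U_j\le-\tfrac\gamma4fU_j .
\]
At a positive interior maximum of $|S_j|/U_j$ it follows that
$\frac\gamma4f|S_j|\le-\Delta_f|S_j|\le|\Delta_fS_j|$. Hence \eqref{eq:PDE}
gives $|S_j|\le C(B+\eps Y+\eps\Sigma)U_j$ on $D$.

If $T+2\le f(x)\le T^*-2$, the ball $B(x,f(x)^{-1/2})$ lies in
$\{|f-f(x)|\le2\}\subset D$. After rescaling it is almost a Euclidean unit
ball, and the drift is bounded. The interior gradient estimate for
\eqref{eq:PDE} on this ball bounds $\nabla S_j(x)$. Altogether,
\begin{equation}\label{eq:Sigma}
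 \Sigma\le C(B+\eps Y+\eps\Sigma).
\end{equation}
If $C\eps\le\gamma/4$, then \eqref{eq:ODE} gives, almost everywhere on each
trajectory of $X$ in $D$,
\[
 X(e^{-\gamma f}y)\le f\bigl(-\tfrac\gamma4e^{-\gamma f}y+C\Sigma\bigr).
\]
These trajectories start on $\{f=T\}$, so $Y\le C(b+\Sigma)$. Combining this
with \eqref{eq:Sigma} for small $\eps$, we obtain
\begin{equation}\label{eq:apriori}
 y+\sigma\le C_1\bigl(be^{\gamma f}+\eps e^{-\gamma(T^*-f)}\bigr)
 \qquad\text{on }D .
\end{equation}
If $T^*=T_b$, then $e^{-\gamma T^*}=b/c$, and \eqref{eq:apriori} proves the
proposition.

\smallskip
\emph{Step 3. The equality $T^*=T_b$.} Since $f$ is proper, it suffices to
show that the inequalities \eqref{eq:good} are strict at each point $z$ with
$f(z)=T^*$. By \eqref{eq:apriori}, $y(z)\le C_1(c+\eps)<\frac1{10}$.

For the curvature, put $\rho=(T^*)^{-1/2}$ and $r=A\rho$. Write
$z=\Psi_s(x)$ with $f(x)=T^*-4A$. On this trajectory segment
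$T^*/4\le|X|^2\le T^*$, so
\[
 4A\rho^2\le s\le16A\rho^2 .
\]
Since $\sqrt f$ is $\frac12$-Lipschitz, $B_g(x,2r)$ lies in
$\{T^*-7A\le f\le T^*-A\}\subset D$. By \eqref{eq:apriori}, on this ball
\[
 |\Rm'|_{g'}\le C|\Rm|+C(c+e^{-\gamma A})\rho^{-2}\le r^{-2},
\]
provided $A$ is large, $c$ is small compared with $A^{-2}$, and $T$ is large.
As $|h|\le\frac1{10}$ there, the ball $B_{g'}(x,r)$ of $M'$ lies between
$B_g(x,r/2)$ and $B_g(x,2r)$. By Lemma~\ref{lem:flat}, its volume is at least
$\alpha(n)r^n$. Pseudolocality therefore gives, with $\eps_0=\eps_0(n)$,
\[
 |\Rm_{g'(t)}|\le(\eps_0A)^{-2}\rho^{-2}
 \qquad\text{on }B_{g'}(x,r/2)\times[-1,-1+(\eps_0A)^2\rho^2].
\]
For $A\ge16\eps_0^{-2}$, the time $t_1=-e^{-s}$ satisfies
$\rho^2\le t_1+1\le(\eps_0A)^2\rho^2$. For large $A$ we can thus apply the
derivative estimates at $(x,t_1)$ on the scale $\rho$. The time-$s$ flow of
$\nabla^{g'}f'$ takes $x$ to $z$, so self-similarity yields
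\[
 |(\nabla')^j\Rm'|_{g'}(z)\le CA^{-2}\rho^{-2-j}<\eps f(z)^{1+j/2}
 \qquad(j\le k+1)
\]
for large $A$. This completes the proof.
\end{proof}

\subsection{Comparison maps}\label{sec:maps}

Suppose that $M$ is not rigid. By (d), there are shrinkers
$(M_i,g_i,f_i,p_i)$, none isometric to $(M,g)$, which converge smoothly to
$(M,g,f,p)$. Fix $T$ so large that Proposition~\ref{prop:propagate} applies
with $(k,\gamma)=(2,\frac12)$ and $X\ne0$ on $\{f\ge T/2\}$. If $M$ is
compact, take $T>2\max f$ and omit the steps below that concern the ends. Put
$\Omega=\{f\le4T\}$ and
\begin{equation}\label{eq:a}
 a_i=\inf_\phi\ \sup_\Omega\bigl(|\phi^*g_i-g|+|\phi^*f_i-f|\bigr),
\end{equation}
where $\phi$ runs over the smooth embeddings $\Omega\to M_i$. Then
$a_i\to0$. By \eqref{eq:f}, the images of almost minimizing embeddings stay
within a fixed distance of $p_i$. On such regions $(g_i,f_i)$ has uniformly
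bounded geometry of every order.

\begin{Lemma}\label{lem:smooth}
Suppose $a_i>0$. For large $i$ there are embeddings
$\psi_i:\{f\le3T\}\to M_i$ such that
$\psi_i^*(g_i,f_i)-(g,f)=O(a_i^\theta)$ in $C^k$, for all $k$ and all
$\theta<1$.
\end{Lemma}

\begin{proof}
Choose embeddings $\phi_i$ with error at most $2a_i$ in \eqref{eq:a}. Let
$K=\{f\le7T/2\}$. Fix $r>0$ small compared with $d(K,\partial\Omega)$ and the
relevant injectivity radii. If $d(x,K)\le r$, then
\[
 d_i(\phi_ix,\phi_ix')=d(x,x')+O(a_i)
\]
whenever one of the two distances is at most $2r$.

Let $\eta$ be smooth, with $\eta'<0$ on $[0,r^2)$ and $\eta=0$ on
$[r^2,\infty)$. The functions $\eta(d(z,\cdot)^2)$ with $d(z,K)<r$ separate
the points and tangent vectors of $K$. Finitely many of them, with centers
$z_\mu$, therefore define an embedding $F$ of a neighborhood of $K$ into a
Euclidean space. Let $\pi$ be a smooth left inverse of $F$ defined near
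$F(K)$. Define $F_i$ on $M_i$ by the same formula, with centers $\phi_i(z_\mu)$,
and put $\pi_i=\pi\circ F_i$. On a neighborhood of $\phi_i(K)$ of fixed size,
all derivatives of $\pi_i$ are uniformly bounded. Since
$F_i\circ\phi_i=F+O(a_i)$,
\begin{equation}\label{eq:inverse}
 d(\pi_i\phi_ix,x)=O(a_i).
\end{equation}
Hence $f\circ\pi_i-f_i$ and, near the diagonal,
$d(\pi_iy,\pi_iy')^2-d_i(y,y')^2$ are $O(a_i)$. Their derivatives of each
order are uniformly bounded. By interpolation, both functions are
$O(a_i^\theta)$ in every $C^k$. The Hessian of the second in $y'$, on the
diagonal, is $2(\pi_i^*g-g_i)$, so this tensor obeys the same bounds.

In particular, $\pi_i$ maps each ball of a fixed small radius
diffeomorphically onto a set containing a ball of half that radius. With
\eqref{eq:inverse}, this shows that $\pi_i$ is injective on $\phi_i(K)$ and
that its image contains $\{f\le3T\}$. Take $\psi_i=\pi_i^{-1}$.
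\end{proof}

\begin{Proposition}\label{prop:compare}
For large $i$ we have $a_i>0$, and there are open embeddings
$\phi_i:M\to M_i$ such that, for all $k$, $\Lambda>0$ and $\theta<1$,
\begin{equation}\label{eq:compare}
 \|\phi_i^*(g_i,f_i)-(g,f)\|_{C^k(\{f\le\Lambda|\log a_i|\})}=O(a_i^\theta).
\end{equation}
\end{Proposition}

\begin{proof}
Let $X_i=\nabla^{g_i}f_i$, with flow $\Psi^i_s$. Suppose an embedding $\phi$
of $\{f\le2T\}$ carries $X$ to $X_i$ on $\{T\le f\le2T\}$. The formula
$\phi(\Psi_sx)=\Psi^i_s(\phi x)$, for $f(x)=T$ and $s\ge0$, extends it to a
local diffeomorphism on $M$. The extension is injective, because $X_i$ points
strictly outward along the boundary of $\phi(\{f\le T\})$, so that a
trajectory which leaves this set never returns.

If $a_i=0$, a minimizing sequence in \eqref{eq:a} subconverges on the
interior of $\Omega$ to an injective map which preserves small distances and
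the potential. This map is a smooth isometric embedding, and it carries $X$
to $X_i$. Extend it as above, and let $b\to0$ in
Proposition~\ref{prop:propagate}. The extension is then an isometric open
embedding of the complete manifold $M$, so it is onto $M_i$. This contradicts
the choice of $M_i$, and so $a_i>0$.

Now take $\psi_i$ from Lemma~\ref{lem:smooth}. Then
$\psi_i^*X_i-X=O(a_i^\theta)$ in every $C^k$. For $f(x)=T/2$, send $\Psi_sx$
to the point reached from $x$ in time $s$ under $\psi_i^*X_i$. On
$\{T/2\le f\le2T\}$ this map differs from the identity by $O(a_i^\theta)$ in
every $C^k$. Join it to the identity by a cutoff in $\{T/2<f<T\}$, compose
with $\psi_i$, and extend along the flows. We obtain open embeddings
$\phi_i:M\to M_i$ with $\phi_i^*X_i=X$ on $\{f\ge T\}$. The pair
$(h_i,u_i)=\phi_i^*(g_i,f_i)-(g,f)$ is $O(a_i^\theta)$ in every
$C^k(\{f\le2T\})$.

Proposition~\ref{prop:propagate} with $(k,\gamma)=(2,\frac12)$ gives
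$h_i=O(a_i^\theta)$ on every compact set. Since
$f_i\circ\Psi^i_s\le e^sf_i$, the image of a compact set stays in a region of
uniformly bounded geometry. Thus $h_i$ is bounded in every $C^k_{\rm loc}$.
By interpolation, $h_i=O(a_i^\theta)$ in $C^k_{\rm loc}$ for all $k$ and
$\theta<1$.

Given $k\ge2$, $\Lambda$ and $\theta\in(0,1)$, choose $\theta'\in(\theta,1)$
and $\gamma\le\frac12$ with $\gamma\Lambda<\theta'-\theta$. Apply
Proposition~\ref{prop:propagate} again, with these $k,\gamma$, a suitable
level $T'\ge T$, and $b=Ca_i^{\theta'}$. On $\{f\le\Lambda|\log a_i|\}$ we
have $be^{\gamma f}\le Ca_i^{\theta'-\gamma\Lambda}$, and powers of $f$ cost
only powers of $|\log a_i|$. This proves \eqref{eq:compare} for $h_i$. The
estimate for $u_i$ follows, because $\dd u_i=h_i(X,\cdot)$ on $\{f\ge T\}$.
\end{proof}

\section{Formal deformations and rigidity}\label{sec:formal}

\subsection{Reduction to finite dimensions}

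Expanding $(g+h)^{-1}$ in a geometric series gives the Taylor series
\[
 \Phi((g,f)+w)=\cD w+\sum_{j\ge2}Q_j(w).
\]
Here $Q_j$ is a homogeneous polynomial of degree $j$ in
$h,\nabla h,\nabla^2h,\dd u$. Its coefficients have polynomial growth with all
their derivatives, so it maps $\cW$ continuously to $\cA$. As for the induced
sequences of \cite[\S2]{LZ}, the equation
\begin{equation}\label{eq:W}
 W(\xi)=\iota\xi-\cG\sum_{j\ge2}Q_j(W(\xi))
\end{equation}
determines a formal power series $W$ on $\ISD$ with coefficients in $\cW$ and
$W(0)=0$. Put $\mathcal K(\xi)=\Phi((g,f)+W(\xi))$. We write $W_\nu$ and
$\mathcal K_\nu$ for the Taylor polynomials of degree $\nu$.

\begin{Proposition}\label{prop:reduce}
Suppose $M$ is not rigid. For every $\nu\ge1$ there is a sequence
$0\ne\xi_i\to0$ in $\ISD$ such that
$\mathcal K_\nu(\xi_i)=O(|\xi_i|^\nu)$ in every seminorm of $\cA$.
\end{Proposition}

\begin{proof}
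We use the sequence of Section~\ref{sec:maps}, and put $\ell_i=|\log a_i|$.
For tensors $U_i$, write $U_i=\cO(s)$ if
$\|U_i\|_{k,\gamma}=O(a_i^{s-\eps})$ for all $k$ and all $\gamma,\eps>0$.
Write $U_i=\cO_c(s)$ if the $U_i$ have compact support and satisfy the
stronger bounds
\[
 \sup_M(1+f)^k\sum_{j\le k}|\nabla^jU_i|=O(a_i^{s-\eps})
 \qquad\text{for all }k\text{ and all }\eps>0 .
\]
Orders add under multiplication, and continuous linear maps on $\cA$ or $\cW$
preserve $\cO(s)$.

\smallskip
\emph{Step 1. Cutoffs.} We need two observations.

(i) Suppose $\|U_i\|_{C^k(\{f\le\Lambda\ell_i\})}=O(a_i^{s-\eps})$ for all
$k,\Lambda,\eps$. This holds, for instance, if $U_i=\cO(s)$. A diagonal
argument gives integers $\Lambda_i\to\infty$ with $\Lambda_i\le\ell_i$ and
\[
 \|U_i\|_{C^{\Lambda_i}(\{f\le2\Lambda_i\ell_i\})}\le a_i^{s-1/\Lambda_i}.
\]
Let $\chi_i=\chi(f/(\Lambda_i\ell_i))$, where $\chi=1$ on $[0,1]$ and $\chi=0$
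on $[2,\infty)$. Since $f\le2\ell_i^2$ on the support of $\chi_i$, we get
$\chi_iU_i=\cO_c(s)$.

(ii) Suppose $U_i=\cO(0)$ vanishes on $\{f\le\Lambda_i\ell_i\}$, where
$\Lambda_i\to\infty$. Then
$\|U_i\|_{k,2\gamma}\le a_i^{\gamma\Lambda_i}\|U_i\|_{k,\gamma}$. So
$U_i=\cO(s)$ for every $s$, which we write as $U_i=\cO(\infty)$.

Call a sequence of pairs $w_i=(h_i,u_i)$ \emph{admissible} if $w_i=\cO_c(1)$
and if, for some $\Lambda_i\to\infty$, the restriction of $(g,f)+w_i$ to
$\{f\le\Lambda_i\ell_i\}$ is the pullback of $(g_i,f_i)$ by an embedding.
Admissible sequences exist by Proposition~\ref{prop:compare} and (i). By (ii)
they satisfy $\Phi((g,f)+w_i)=\cO(\infty)$. Since $w_i$ is uniformly small,
Taylor's formula gives
\begin{equation}\label{eq:Taylor}
 \cD w_i+\sum_{j=2}^\nu Q_j(w_i)=\cO(\nu+1).
\end{equation}

\smallskip
\emph{Step 2. The gauge.} Every admissible sequence has $\Theta w_i=\cO(1)$.
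Suppose one has $\Theta w_i=\cO(s)$ with $s\ge1$. Using (i), cut off
$\cZ\Theta w_i$ to a vector field $Z_i=\cO_c(s)$. By (ii) and
$\Theta^2=\Theta$,
\[
 \Lie_{Z_i}(g,f)=\Theta w_i+\cO(\infty).
\]
Let $F_i^\tau$, $0\le\tau\le1$, be the flow of $-Z_i$. By
Lemma~\ref{lem:flat}, the metrics $(1+f(x))g$ have uniformly controlled
charts at $x$. In these charts $F_i^\tau$ tends to the identity in every
$C^k$, uniformly in $x$ and $\tau$. So pullback by $F_i^\tau$ preserves the
classes $\cO_c$ and changes $f$ by $o(1)$. Put
$w_i'=(F_i^1)^*((g,f)+w_i)-(g,f)$. Then
\[
 w_i'=w_i-\Lie_{Z_i}(g,f)+\int_0^1(F_i^\tau)^*
 \bigl[(1-\tau)\Lie_{Z_i}^2(g,f)-\Lie_{Z_i}w_i\bigr]\,\dd\tau ,
\]
and the integral is $\cO_c(s+1)$. Hence $w_i'$ is admissible and
$\Theta w_i'=\cO(s+1)$. After $\nu$ such steps we may assume that
$\Theta w_i=\cO(\nu+1)$.

\smallskip
\emph{Step 3. The expansion.} Put $\xi_i=\Pi w_i=\cO(1)$. By \eqref{eq:split}
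and \eqref{eq:Taylor},
\[
 w_i=\iota\xi_i-\cG\sum_{j=2}^\nu Q_j(w_i)+\cO(\nu+1)\qquad\text{in }\cW .
\]
Comparing with \eqref{eq:W} one order at a time gives
$w_i=W_\nu(\xi_i)+\cO(\nu+1)$. Substituting this in \eqref{eq:Taylor} gives
$\mathcal K_\nu(\xi_i)=\cO(\nu+1)$.

It remains to bound $\xi_i$ from below. Both shrinkers satisfy
$f=\Sc+|\nabla f|^2$, so $|u_i|\le C(\|h_i\|_{C^2(\Omega)}+|\dd u_i|)$ on
$\Omega$. As $a_i$ is the infimum \eqref{eq:a},
\[
 a_i\le C\bigl(\|h_i\|_{C^2(\Omega)}+\|\dd u_i\|_{C^0(\Omega)}\bigr)
 \le C|\xi_i|+O(a_i^{3/2}).
\]
Thus $0<a_i\le C|\xi_i|$ for large $i$, and the proposition follows.
\end{proof}

\subsection{Proof of the rigidity theorems}

\begin{proof}[Proof of Theorem~\ref{thm:ISD}]
If $M$ is not rigid, Proposition~\ref{prop:reduce} produces nonzero elements
of $\ISD$.
\end{proof}

We use the real Nullstellensatz for formal power series; see \cite{Me} and
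\cite[Chapter~IV]{Ruiz}. Let $I$ be an ideal of $\R[[\xi^1,\dots,\xi^l]]$,
and suppose that a series $P$ vanishes on every arc
$\xi(t)\in(t\R[[t]])^l$ on which $I$ vanishes. The theorem states that
$P^{2e}+\sum_aP_a^2\in I$ for some $e\ge1$ and finitely many series $P_a$.

\begin{proof}[Proof of Theorem~\ref{thm:formal}]
Let $I$ be the ideal of formal series on $\ISD$ generated by the series
$\mathcal K(\xi)(v,v)$ with $v\in TM$. If $I$ vanished on a nonzero arc
$\xi(t)$, then $(g,f)+W(\xi(t))$ would be a nontrivial formal deformation. So
$I$ vanishes only on the zero arc, and the Nullstellensatz applies to
$P=|\xi|^2$. It gives a finite identity
\[
 |\xi|^{4e}+\sum_aP_a(\xi)^2=\sum_bC_b(\xi)\,\mathcal K(\xi)(v_b,v_b).
\]
Truncate all the series at degree $\nu=4e+1$. For small $\xi\in\ISD$ we obtain
\[
 |\xi|^{4e}\le C\sum_b|\mathcal K_\nu(\xi)(v_b,v_b)|+C|\xi|^{\nu+1}.
\]
This excludes the sequence in Proposition~\ref{prop:reduce}, so $M$ is rigid.
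\end{proof}

\subsection{The converse for AC shrinkers}

Let $M$ be AC and $0<\alpha<1$. Let $C^{k,\alpha}_\beta$ be the conically
scaled H\"older spaces of \cite[Definition~3.9]{LYZ}, in which
$|\nabla^ju|=O(d^{\beta-j})$. Put
\[
 \mathcal B=\{h\in C^{2,\alpha}_0(S^2T^*M):\ \nabla_Xh\in C^{0,\alpha}_{-2}\}.
\]
By \cite[Propositions~3.22 and~4.10]{LYZ}, if $h\in H^1_f$ and
$Lh\in C^{0,\alpha}_{-2}$, then $h\in\mathcal B$. Together with
Lemma~\ref{lem:Green}, this shows that $L:\mathcal B\to C^{0,\alpha}_{-2}$ is
Fredholm. For compact $M$ we use the unweighted spaces, where these facts are
classical.

\begin{proof}[Proof of Theorem~\ref{thm:converse}]
In view of Theorem~\ref{thm:formal}, it suffices to construct the arc from a
nontrivial formal deformation $(g_t,f_t)$, with leading term $t^mh_m$, and to
show that $M$ is then not rigid. The Gaussian shrinker has $\ISD=\{0\}$,
since its $\ker L$ consists of constant tensors. So $M$ is not flat. It then
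has no nonzero parallel vector field \cite[\S6.5]{LYZ}, and its potential is
unique.

\smallskip
\emph{Step 1. An arc of solitons.} For $g'=g+h$, let
$V(g')=\tr_{g'}(\nabla^{g'}-\nabla)$ be the DeTurck field. By
Lemma~\ref{lem:Green}, there is a finite-dimensional space $\mathcal E$ of
compactly supported vector fields with
$\cA(TM)=(\Delta_f+\frac12)\cA(TM)+\mathcal E$. Define
\[
 \mathcal F(h,E)=g'-2\Ric_{g'}-\Lie_{X-V(g')+E}\,g'
 =Lh-\Lie_Eg'+\mathcal N(h).
\]
Here $\mathcal N(h)$ is a sum of terms $h*\nabla^2h$, $\nabla h*\nabla h$ and
$\Rm*h*h$, with coefficients analytic in $h$. So $\mathcal F$ is an analytic
map from a neighborhood of zero in $\mathcal B\times\mathcal E$ to
$C^{0,\alpha}_{-2}$. Its differential at zero is Fredholm.

Consider the formal vector field $E_t=\nabla^{g_t}f_t-X+V(g_t)$. Applying
$\exp(t^j\Lie_Z)$ to $(g_t,f_t)$ leaves the coefficients of $E_t$ below order
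$j$ unchanged. It changes the $j$th coefficient by
\[
 [Z,X]+\Delta Z+\Ric(Z)=(\Delta_f+\tfrac12)Z .
\]
Doing this for $j=m,m+1,\dots$ with tempered fields, we arrange that all
coefficients of $E_t$ lie in $\mathcal E$. Then $\mathcal F(g_t-g,E_t)=0$
formally. The leading coefficient of $g_t-g$ is now
$\tilde h_m=h_m+\Lie_Zg$ with $Z$ tempered. By induction every coefficient
lies in $\mathcal B$, because the equation places its image under $L$ in
$C^{0,\alpha}_{-2}$.

Lyapunov--Schmidt reduction turns $\mathcal F=0$ into finitely many analytic
equations in finitely many unknowns, for formal as well as actual solutions.
By Artin's theorem \cite{Artin}, a formal solution of such a system agrees to
any given order with a convergent one. We obtain an analytic arc of zeros of
$\mathcal F$, whose metrics we again denote by
\[
 g_t=g+t^m\tilde h_m+O(t^{m+1}).
\]
They are smooth by elliptic regularity. They are complete shrinking solitons
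with bounded curvature, so they admit gradient structures by Naber's theorem
\cite[Theorem~1.2]{Naber}. The soliton constant is still $\frac12$, because a
complete nonflat manifold has no proper homothety. Let $f_t$ now denote the
normalized potential, and $p_t$ a minimum point.

The points $p_t$ stay bounded as $t\to0$. Otherwise $(M,g_t,p_t)$ would
subconverge to $\R^n$, and the rigidity of the Gaussian shrinker would force
$g_t$ to be flat along a sequence. It follows that $f_t$ subconverges in
$C^2_{\rm loc}$ to a potential of $g$, which is $f$. Hence $p_t$ subconverges
to a minimum point $p$ of $f$. It remains to show that $g_t$ is not isometric
to $g$ for small $t\ne0$.

\smallskip
\emph{Step 2. Nontriviality.} Suppose $g_t=\varphi_t^*g$ along a sequence
$0\ne t\to0$. Then $\varphi_t^*f=f_t$, so $\varphi_t$ subconverges to an
isometry of $g$. Among all isometries $(M,g_t)\to(M,g)$, choose $\varphi_t$ to
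minimize the distance $\eps_t$, in a fixed chart, between its one-jet at $p$
and that of the identity. Then $\eps_t\to0$. Integrating the equation
$\nabla\dd\varphi_t=\dd\varphi_t\circ(\nabla^{g_t}-\nabla)$ along paths from
$p$ shows that, on compact sets, $\varphi_t=\exp Y_t$ with
$Y_t=O(\eps_t+|t|^m)$ in $C^2$. A subsequence of $Y_t/(\eps_t+|t|^m)$
converges in $C^1_{\rm loc}$ to a field $Y$ with
\[
 \Lie_Yg=\lambda\tilde h_m,\qquad \lambda=\lim\frac{t^m}{\eps_t+|t|^m}.
\]
If $\lambda=0$, then $Y$ is Killing. Composing $\varphi_t$ with its flow for
time $-\eps_t$ reduces the distance to $o(\eps_t)$, contrary to minimality.
So $\lambda\ne0$. The field $Y$ is smooth and satisfies
$|\nabla^2Y|\le C(|\Rm||Y|+|\nabla\tilde h_m|)$. Hence $Y$ and $\nabla Y$
grow at most exponentially in $d$, and we may integrate by parts:
\[
 \lambda\|h_m\|_{L^2_f}^2=\lambda\langle h_m,\tilde h_m\rangle_f
 =\langle h_m,\Lie_Yg\rangle_f=0 .
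\]
This contradicts $h_m\ne0$.
\end{proof}

\section{Application: Products with Euclidean space}\label{sec:product}

The obstruction to nonsplit deformations comes from the following identity.

\begin{Lemma}\label{lem:Hessian}
Let $v$ be a tempered function. Put $H=\nabla^2v$ and
$Y=\delta H-\frac12\nabla\tr H$. Then
\begin{equation}\label{eq:Hessian}
 \int_M\langle\Delta H+2\Rm(H)-\Lie_Yg,\,H\rangle\,e^{-f}\dd V=0 .
\end{equation}
The same identity holds, as an identity of formal series, when $(g,f)$ is
replaced by a formal solution of $\Phi=0$ with tempered coefficients and
constant term $(g,f)$.
\end{Lemma}

\begin{proof}
Commuting derivatives, and using $\delta_f\Ric=0$ and $L\Ric=\Ric$, gives
\[
 (\nabla_i-f_i)\nabla_k\Ric_{ij}=\tfrac12\Ric_{jk}-\Rm(\Ric)_{jk}
 =\tfrac12\Delta_f\Ric_{jk}.
\]
So the one-form
$\beta_i=(\nabla_k\Ric_{ij}-\frac12\nabla_i\Ric_{jk})v_jv_k$ satisfies
$\delta_f\beta=\langle\nabla_{\nabla v}\Ric,H\rangle$. On the other hand,
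$\Lie_{\nabla v}\Ric$ is the variation of $\Ric$ in the direction
$\Lie_{\nabla v}g=2H$. The first variation formula therefore gives
\[
 \nabla_{\nabla v}\Ric=-\Delta H-2\Rm(H)+\Lie_Yg .
\]
Integration proves \eqref{eq:Hessian}. The pointwise computation uses only
differentiation and algebra, so it is valid for formal solutions. Their
coefficients are tempered, so the divergence integrates to zero at each
order.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:product}]
The product $M=N\times\R^d$, with $f=f_N+|x|^2/4$ and $n=q+d$, satisfies
\eqref{S}. By Theorem~\ref{thm:formal}, it suffices to prove that it is
formally rigid.

We first describe $\ISD(M)$, as in \cite[\S2.3]{FL}. The operator $L$
preserves the three blocks of a symmetric tensor. On the mixed and Euclidean
blocks it equals $\Delta_f$, so these blocks are parallel for an element of
$\ISD(M)$. The mixed block vanishes because $N$ has no parallel vector field.
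The Euclidean block is a constant matrix $B$ with weighted divergence
$-Bx/2$, so it vanishes too. Let $\mathcal H_j$ be the space of Hermite
polynomials of degree $j$, on which $\Delta_f=-j/2$. Expanding the remaining
block gives the finite sum
\[
 \ISD(M)=\ISD(N)\oplus K_+,\qquad
 K_+=\bigoplus_{j\ge1}\mathcal H_j\otimes\mathscr E_{j/2}.
\]

Suppose $(g,f)+\sum_{j\ge m}t^jw_j$ is a nontrivial formal deformation of
$M$. We show by induction on $l\ge m$ that, after formal diffeomorphisms which
do not change $w_m$, the coefficient $w_l$ is pulled back from $N$. This gives
a nontrivial formal deformation of $N$, which is a contradiction.

Assume that all $w_j$ with $j<l$ are pulled back from $N$. The equation at
order $l$ is $\cD w_l=\sigma$, where $\sigma$ is pulled back from $N$. Take
the $N$-block of this equation and average it over $\R^d$ with the Gaussian
measure. By \eqref{eq:D}, the result is $\cD\bar w=\sigma$ for a tempered
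pair $\bar w$ on $N$. Here the tensor part of $\bar w$ is the average of the
$N$-block of $h_l$, and its function $\frac12\tr\bar h-\bar u$ is the average
of $\frac12\tr h_l-u_l$. By Proposition~\ref{prop:split},
\[
 w_l=\bar w+\iota\xi+\Lie_Z(g,f),\qquad \xi\in\ISD(M).
\]
For $l=m$ we take $\bar w=0$ and $Z=0$. Remove the last term by applying
$\exp(-t^l\Lie_Z)$. It remains to show that the $K_+$-component $a$ of $\xi$
vanishes.

Modulo $t^{l+1}$, the metric $g_t$ is a product metric plus $t^la$. So for a
Euclidean coordinate $x^\mu$,
\[
 \nabla^2_{g_t}x^\mu=\tfrac12t^lk+O(t^{l+1}),\qquad k=\partial_\mu a .
\]
Note that $\delta_fk=0$ and $Lk=\frac12k$. Apply Lemma~\ref{lem:Hessian} to
$(g_t,f_t)$ with $v=x^\mu$. The coefficient of $t^{2l}$, together with
\eqref{eq:f}, gives
\[
 0=\int_M\langle Lk+\nabla_Xk,k\rangle e^{-f}
 =\frac12\int_M\Bigl(1+f-\frac n2\Bigr)|k|^2e^{-f}.
\]
Write $k=\sum_{j\ge1}k_j$ with
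$k_j\in\mathcal H_{j-1}\otimes\mathscr E_{j/2}$, and split
\[
 1+f-\frac n2=\Bigl(1+f_N-\frac q2\Bigr)+\Bigl(\frac{|x|^2}4-\frac d2\Bigr).
\]
The cross terms of the first summand vanish on integrating over $\R^d$. Those
of the second vanish on integrating over $N$. For $P\in\mathcal H_{j-1}$,
Gaussian integration by parts gives
$\int(|x|^2/4-d/2)P^2=\int P\,x\cdot\nabla P=(j-1)\int P^2$. Therefore
\[
 \sum_{j\ge1}\int_M\Bigl(f_N+j-\frac q2\Bigr)|k_j|^2e^{-f}=0 .
\]
By \eqref{eq:positive}, $k=0$. This holds for every $\mu$, so $a=0$, and the
induction is complete.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:FIK}]
The FIK shrinker $N^4$ is AC and not flat, so it satisfies \eqref{S} and has
no nonzero parallel vector field. By \cite[Theorem~1]{NO}, in the form used in
\cite[\S6.5]{LYZ}, $L$ is negative definite on the tensors in $\ker\delta_f$
that are orthogonal to $\Ric$. Since $L\Ric=\Ric$, it follows that
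$\mathscr E_0=\mathscr E_{1/2}=\{0\}$. Thus $N$ is formally rigid, and
\eqref{eq:positive} is vacuous for $j=1$. For $j\ge2$ it holds because
$f_N\ge\Sc>0$. Theorem~\ref{thm:product} applies.
\end{proof}

\end{document}
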